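\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\G}{\Gamma}
\newcommand{\V}{\mathcal V}
\newcommand{\vv}{\mathbf v}
\newcommand{\sv}{\mathfrak s}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Distances in hyperbolic lattices]{Higher correlations of distances\\ in hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{lattice points, hyperbolic space, Poisson statistics, decoupling}
\subjclass[2020]{Primary 11P21; Secondary 11F72, 22E40, 42B15}

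\begin{abstract}
For $\G$ any lattice of isometries of hyperbolic $n$-space, we study the distances from a centre to the points of an orbit, on the scale of their mean spacing. We prove that, for almost every centre, the correlations of all orders $k\le n/2-1$ are those of a Poisson process. On average over the centre the same holds for $k\le n-2$. The main step bounds the number of approximate affine relations between orbit points by decoupling for the light cone. An arithmetic example shows that the averaged statement fails for $k\geq n+3$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Hn$ be hyperbolic $n$-space, with distance $\rho$, and let $\G\subset SO^+(1,n)$ be a cocompact or cofinite discrete group. Fix $w\in\Hn$, with stabilizer $\G_w$. Given a centre $z$, we attach to each point $x$ of the orbit $\G w$ the number
$$\lambda(z,x)=\frac{\vol\{y\in\Hn:\rho(z,y)\le\rho(z,x)\}}{|\G_w|\,\vol(\G\backslash\Hn)}.$$
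The hyperbolic lattice point problem concerns the counting function of these numbers. By the theorem of Lax and Phillips \cite{lp}, there is a $\kappa>0$ such that
\begin{equation}\label{count}
\#\{x\in\G w:\lambda(z,x)\le t\}=t+O(t^{1-\kappa}),
\end{equation}
uniformly for $z$ in a compact set. Hill and Parnovski \cite{hp} studied the variance of this count as $z$ varies. For $\G$ cocompact, Chatzakos and Dimakis \cite{cd} recently showed that the error is $O(t^{1/2+\epsilon})$ for almost every $z$. This describes the sequence $\lambda(z,x)$ in intervals longer than $t^{1/2+\epsilon}$.

The mean spacing of the sequence is $1$, and the problem we consider is whether it behaves like a Poisson process on that scale. For $k\ge2$ and $f$ a compactly supported Riemann integrable function on $\R^{k-1}$, the $k$-level correlation is
$$R_k(f,T;z)=\frac1T\sum_{\substack{x_1,\dots,x_k\in\G w\text{ distinct}\\ \lambda(z,x_1)\le T}}f\big(\lambda(z,x_2)-\lambda(z,x_1),\dots,\lambda(z,x_k)-\lambda(z,x_1)\big).$$
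For a Poisson process the limit as $T\to\infty$ is $\int f$.

For Euclidean lattices this question is a case of the conjecture of Berry and Tabor \cite{bt}. Sarnak \cite{sarnak} proved that the pair correlation is Poissonian for almost every plane lattice. VanderKam \cite{vdk} treated almost every lattice of large dimension, for orders up to about half the dimension. Marklof \cite{marklof} obtained the pair correlation for a fixed lattice and a Diophantine centre. In hyperbolic space the fine statistics of the \emph{directions} of orbit points are known, and they are not Poissonian: see Kelmer and Kontorovich \cite{kk}, Risager and S\"odergren \cite{rs}, and Marklof and Vinogradov \cite{mv}. We know of no published result on the higher correlations of the distances.

In section \ref{averaging} we prove the following two theorems.

\begin{theorem}\label{thmae}
Let $\G$ be a lattice in $SO^+(1,n)$, let $w\in\Hn$, and let $2\le k\le n/2-1$. Then, for almost every $z\in\Hn$ and every $f$ as above,
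$$\lim_{T\to\infty}R_k(f,T;z)=\int_{\R^{k-1}}f(y)\,dy.$$
\end{theorem}

\begin{theorem}\label{thmmean}
Let $\G$ be a lattice in $SO^+(1,n)$, let $w\in\Hn$, and let $2\le k\le n-2$. Then, for every ball $B\subset\Hn$ and every $f$ as above,
$$\lim_{T\to\infty}\frac1{\vol(B)}\int_BR_k(f,T;z)\,dz=\int_{\R^{k-1}}f(y)\,dy.$$
\end{theorem}

It follows that the gap distribution approaches the exponential law as the dimension grows, uniformly in the group. Write $\lambda_1\le\lambda_2\le\cdots$ for the numbers $\lambda(z,x)$.

\begin{corollary}\label{gaps}
Let $n\ge6$ and $m=\lfloor n/2\rfloor-2$. For almost every $z$ and every $r>0$,
$$\limsup_{N\to\infty}\left|\frac1N\#\{j\le N:\lambda_{j+1}-\lambda_j>r\}-e^{-r}\right|\le\frac{r^m}{m!}.$$
\end{corollary}

Finally, in section \ref{arithmetic} we show that Theorem \ref{thmmean} is false for $k\ge n+3$ when $\G$ is the group of integral matrices and $n\geq 5$. Its range is therefore optimal up to an additive constant.

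\begin{remark}
The difficulty begins at $k=4$. Three distinct rays of the light cone are always linearly independent. Four rays are dependent whenever their endpoints lie on a circle, and an abundance of such configurations would change the limit.
\end{remark}

\begin{remark}
The use of estimates for the cone in incidence problems goes back to Wolff \cite{wolff}. Bourgain and Demeter \cite{bd} used their decoupling theorem to count additive relations with fixed coefficients, and we adapt this idea to arbitrary real coefficients. Lemma \ref{flat} is an elementary relative of the incidence bounds for well-spaced objects of Guth, Solomon and Wang \cite{gsw}.
\end{remark}

\begin{remark}
We do not obtain the correlations of all orders in a fixed dimension, see Conjecture \ref{conj}.
\end{remark}

\section{Orbit points in thin slabs}

\subsection{Outline of the proof}
We use the model $\Hn=\{x\in\R^{n+1}:\ip xx=1,\ x_0>0\}$, where $\ip xy=x_0y_0-x_1y_1-\dots-x_ny_n$. Thus $\cosh\rho(x,y)=\ip xy$. We put $o=(1,0,\dots,0)$ and write $|\cdot|$ for both the Euclidean norm and Lebesgue measure. Throughout, $T$ is large and
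$$d=n-1\ge3,\qquad X=T^{1/d}.$$
Implied constants may depend on the fixed data ($\G$, $w$, $B$, test functions and exponents), but not on $T$. We have
$$\lambda(z,x)=\Lambda(\ip zx),\qquad \Lambda(c)=\text{const}\cdot\int_1^c(y^2-1)^{(d-1)/2}\,dy.$$
Letting both the centre and the radius vary makes the problem linear, according to the following dictionary.

\medskip
\begin{center}
\begin{tabular}{|c|c|}
\hline
In $\Hn$ & In $\R^{n+1}$\\ \hline
orbit point $x$ & $v=x/X$, close to the light cone\\ \hline
centre $z$ and level $t=\Lambda(c)\asymp T$ & $u=Xz/c$\\ \hline
$\lambda(z,x)=t+O(1)$ & $\ip vu=1+O(1/T)$\\ \hline
\end{tabular}
\end{center}
\medskip

We must therefore add up the volumes of the $p$-fold intersections of about $T$ slabs of width $1/T$. Here $p=k$ for the mean and $p=2k$ for the variance. The transversality of a tuple $\vv=(v_1,\dots,v_p)$ is measured by
$$\sv(\vv)=\min_{|t|=1}|t_1v_1+\dots+t_pv_p|.$$
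Transversal tuples give the Poisson term (section \ref{transversal}). A tuple satisfying an affine relation can have an intersection of volume $T^{1-p}$, so we need far fewer than $T^{p-1}$ such tuples. For a grid in a hyperplane this is false because of parallelograms. For points near the cone we prove it in section \ref{degenerate}.

\subsection{Admissible families}
Let $0<\kappa\le1/d$. Consider a finite family of vectors $v=v_0(1,\omega_v)\in\R^{n+1}$, with repetitions allowed. We call it \emph{admissible} if it has the following properties.
\begin{enumerate}
\item[(A1)] We have $0<v_0\asymp1$ and $|\omega_v|=1+O(X^{-2})$. Every ball of radius $1/X$ in $\R^n$ contains $O(1)$ of the $\omega_v$.
\item[(A2)] Every ball of radius $\ell\in[T^{-\kappa},1]$ in $\R^{n+1}$ contains $O(\ell^{d+1}T)$ members.
\item[(A3)] There are $O(T^{3/4})$ pairs of distinct members with $|v-v'|\le T^{-1/2}$.
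\end{enumerate}
By (A1), a ball of radius $\ell\gg1/X$ in $\R^n$ contains $O(\ell^dT)$ of the $\omega_v$. For a large constant $C_0$ let
$$\V=\{x/X:\ x\in\G w,\ X/C_0\le x_0\le C_0X\}.$$
For $1/2\le a\le2$ let $\V_a$ be the disjoint union of $\V$ and $a^{-1}\V$.

\begin{lemma}\label{admissible}
If $\kappa$ is small enough, then $\V$ is admissible. The family $\V_a$ satisfies \textup{(A1)} and \textup{(A2)} for all $a$, and \textup{(A3)} for all $a$ outside a set of measure $O(T^{-1/4})$.
\end{lemma}

\begin{proof}
The points with $x_0\asymp X$ and direction in a given ball of radius $1/X$ form a set of bounded hyperbolic diameter. As the orbit is uniformly discrete, (A1) follows.

For distinct orbit points we have $|x-x'|^2\ge2\ip x{x'}-2\gg1$. Hence distinct members of $\V$ are $\gg 1/X$ apart, and the pairs counted in (A3) consist of one member of $\V$ and one of $a^{-1}\V$. Their directions differ by $O(T^{-1/2})$, which leaves $O(T)$ candidate pairs $(x,x')$. Each candidate is counted for a set of $a$ of measure $O(T^{-1/2})$. Markov's inequality gives (A3).

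For (A2) we use exponential mixing, see \cite[\S2.4]{km}. Let $G=SO^+(1,n)$. There are $\kappa_0,l>0$ such that, for smooth $\phi_1,\phi_2$ supported in a fixed compact part of $\G\backslash G$ and $y\in G$,
\begin{equation}\label{mixing}
\int_{\G\backslash G}\phi_1(gy)\phi_2(g)\,dg=\frac{\int\phi_1\int\phi_2}{\vol(\G\backslash G)}+O\big(e^{-\kappa_0\rho(o,yo)}\|\phi_1\|_{C^l}\|\phi_2\|_{C^l}\big).
\end{equation}
We may assume that $\ell$ is small and that the given ball $E$ meets $\V$. Write $w=g_wo$. Let $\phi_1,\phi_2$ be the periodizations of non-negative bumps of integral $1$ and radius $\ell$, placed at $g_w$ and at the identity. Let $E'$ be the ball concentric with $E$ of radius $C\ell$, with $C$ large. We integrate \eqref{mixing} over $\{y:yo/X\in E'\}$, a set of measure $O(\ell^{d+1}T)$. After unfolding, each $\gamma\in\G$ with $\gamma w/X\in E$ contributes $1$ to the left side. The number of these $\gamma$ is therefore $\ll\ell^{d+1}T(1+X^{-\kappa_0}\ell^{-O(1)})$.
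\end{proof}

We fix $\kappa\le 1/d$ so that Lemma \ref{admissible} and \eqref{count} both hold. For a fixed $\alpha$ with $0<\alpha\le\kappa/5$ we set
\begin{equation}\label{scales}
\sigma=T^{-\alpha},\qquad\Delta=\frac1{\sigma^dT}.
\end{equation}
Then $\sigma^{-3}\le\sigma^{-d}\le T^{1/5}$ and $\Delta\le T^{-4/5}$.

Partition the unit sphere $S^d$ into \emph{caps} $\theta$ of diameter $O(\sigma)$, each containing a disc of radius $\sigma$ about a point $\omega_\theta$. We write $v\in\theta$ if $\omega_v/|\omega_v|\in\theta$. A \emph{cell} $Q$ consists of the members of one cap with $v_0$ in one interval $[j\sigma,(j+1)\sigma)$. There are $O(\sigma^{-d})$ caps, each with $O(1/\sigma)$ cells.

For $|e|\asymp1$ the set $\{\omega\in S^d:|\ip{(1,\omega)}e|\le\tau\}$ has area $O(\tau)$, because $d\ge2$. Hence
\begin{equation}\label{belt}
\#\{\theta:|\ip{(1,\omega_\theta)}e|\le\tau\}\ll\tau\sigma^{-d}\qquad(\tau\ge\sigma).
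\end{equation}
For $p\le n$, call $(\theta_1,\dots,\theta_p)$ \emph{singular} if there are members $v_i\in\theta_i$ with $\sv(\vv)\le\sigma$. In that case one of the vectors $(1,\omega_{\theta_i})$ lies within $O(\sigma)$ of the span of the others. Applying \eqref{belt} with $e$ orthogonal to this span for $\ip\cdot\cdot$, we get
\begin{equation}\label{singular}
\#\{\text{singular }(\theta_1,\dots,\theta_p)\}\ll\sigma^{1-dp}.
\end{equation}

\subsection{Moment estimates}

\begin{lemma}\label{flat}
Let $A\ge1$ and $\beta>2$. Let $\Xi$ be a set of at most $A$ points in the unit ball of $\R^d$ such that
$$\#\{\xi'\in\Xi:0<|\xi'-\xi|\le\ell\}\le A\ell^\beta\qquad(\xi\in\Xi,\ \ell>0).$$
For arbitrary reals $b_\xi$ let $N(y_0,y)$ be the number of $\xi\in\Xi$ with
\begin{equation}\label{flatslab}
|y_0+\xi\cdot y-b_\xi|\le1/A.
\end{equation}
Then, for $1\le q<\beta$,
$$\int_{|y|\le1}\int_\R N(y_0,y)^q\,dy_0\,dy\ll_{d,\beta,q}1.$$
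\end{lemma}

\begin{proof}
Let $S\subset\Xi$ have $m$ points, with $m$ larger than a suitable constant. We claim that, for at least $m/2$ points $\xi\in S$, there are $1\le j\le d$ and $\xi_1,\dots,\xi_j\in S\setminus\{\xi\}$ with
\begin{equation}\label{wedge}
W:=|(\xi_1-\xi)\wedge\dots\wedge(\xi_j-\xi)|\gg mP^2,\qquad P:=\prod_{i\le j}|\xi_i-\xi|.
\end{equation}
Let $Y_\xi$ consist of the standard basis vectors and the vectors $(\xi'-\xi)/|\xi'-\xi|^2$, $\xi'\in S\setminus\{\xi\}$. Put
$$K_\xi=\{h\in\R^d:|h\cdot\zeta|<1/2\text{ for all }\zeta\in Y_\xi\}.$$
A point of $\xi+K_\xi$ is strictly closer to $\xi$ than to any other point of $S$. The sets $\xi+K_\xi$ are thus disjoint, and they lie in a fixed ball. So $|K_\xi|\ll1/m$ for at least half of the $\xi$. For such a $\xi$ choose $\zeta_1,\dots,\zeta_d\in Y_\xi$ with $|\det(\zeta_i)|$ maximal. By Cramer's rule every $\zeta\in Y_\xi$ is a combination of them with coefficients in $[-1,1]$. Hence $K_\xi$ contains $\{h:\max_i|h\cdot\zeta_i|<1/(2d)\}$, and $|\det(\zeta_i)|\gg m$. Deleting the standard basis vectors among the $\zeta_i$ does not decrease the norm of their wedge product. Some $\zeta_i$ remains, since $m$ is large. This proves the claim.

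Since $W\le P$, \eqref{wedge} implies $mP\ll1$. Fix $\gamma$ with $\max(q,2)<\gamma<\beta$. The set of $(y_0,y)$, $|y|\le1$, on which $\xi,\xi_1,\dots,\xi_j$ all satisfy \eqref{flatslab} has measure
$$\ll A^{-j-1}W^{-1}\ll A^{-j-1}m^{-1}P^{-2}\ll A^{-j-1}m^{1-\gamma}P^{-\gamma}.$$
Every point with $N\ge m$ lies in at least $m/2$ of these sets. The hypothesis gives $\sum_{\xi'\ne\xi}|\xi'-\xi|^{-\gamma}\ll A$. Summing over $j$, $\xi$ and the $\xi_i$, we find $|\{N\ge m\}|\ll m^{-\gamma}$. For bounded $m$ we use $\iint N\ll1$. The lemma follows as $q<\gamma$.
\end{proof}

\begin{lemma}\label{moments}
Assume \textup{(A1)} and \textup{(A2)}. Let $1\le q\le d-1/2$, let $b_v$ be arbitrary reals, and let $U\subset\R^{n+1}$ be any unit ball. Then
\\ a) for every cell $Q$ and $\delta\ge\Delta$,
$$\int_U\big(\#\{v\in Q:|\ip vu-b_v|\le\delta\}\big)^q\,du\ll\sigma(\delta/\Delta)^q;$$
b) for $\delta\ge1/T$,
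$$\int_U\big(\#\{v:|\ip vu-b_v|\le\delta\}\big)^q\,du\ll(\delta T)^q.$$
\end{lemma}

\begin{proof}
a) Changing the $b_v$, we may centre $U$ at $0$. After a rotation, the cap of $Q$ has $\omega_\theta=(0,\dots,0,1)$. Write $\omega_v=(C_1\sigma\xi_v,\omega_{v,n})$, with $C_1$ a constant such that $|\xi_v|\le1$. By (A1) we can split $Q$ into $O(1)$ parts in which the $\xi_v$ are $1/(\sigma X)$-separated, and it is enough to treat one part.

We count the $\xi_v$ in a ball of radius $\ell$, where $1/(\sigma X)\le\ell\le1$. If $\sigma\ell\ge T^{-\kappa}$, the corresponding $v$ lie in $O(1/\ell)$ balls of radius $\sigma\ell$. By (A2) they number $O(\sigma^{d+1}T\ell^d)$. Otherwise $\ell\le\sigma^4$, and by (A1) their number is $\ll(\sigma\ell)^dT\le\sigma^{d+1}T\ell^{d-1/4}$. So Lemma \ref{flat} applies with $A\asymp\sigma^{d+1}T=\sigma/\Delta$ and $\beta=d-1/4$.

Fix $u_n$, and put $y_0=u_0/(C_1\sigma)$ and $y=-(u_1,\dots,u_d)$. The inequality $|\ip vu-b_v|\le\delta$ implies $|y_0+\xi_v\cdot y-b_v'|\ll\delta/\sigma$, where $b'_v$ does not depend on $(y_0,y)$. This range is covered by $O(\delta/\Delta)$ ranges of the form \eqref{flatslab}. Minkowski's inequality and $du_0=C_1\sigma\,dy_0$ give the result.

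b) Repeat the argument with $\sigma$ replaced by a small constant. The hypothesis of Lemma \ref{flat} then follows from (A1), with $A\asymp T$, and there are $O(1)$ cells.
\end{proof}

\section{The degenerate case}\label{degenerate}

In this section we fix an admissible family. Our aim is the following bound.

\begin{proposition}\label{negligible}
Let $2\le p\le d-1$ and $C\ge1$, and put
$$E(\vv)=\{u:|u|\le C,\ |\ip{v_i}u-1|\le C/T\text{ for }1\le i\le p\}.$$
For every $\epsilon>0$ there is an $\eta>0$ such that
$$\sum_{\sv(\vv)\le T^{-\epsilon}}|E(\vv)|\ll T^{-\eta},$$
where the sum is over $p$-tuples of distinct members.
\end{proposition}

\subsection{An application of decoupling}
For $L\ge1$ let $\Pi_\theta$ be the set of frequencies within $O(L\sigma^2)$ of
$$\{r(1,-\omega):\ r\asymp L,\ \omega\in S^d,\ |\omega-\omega_\theta|\ll\sigma\}.$$
Put $p_0=2+4/d$. The decoupling theorem for the cone in $\R^{d+2}$ \cite[Theorem 1.2]{bd} states that, if $\widehat F_\theta$ is supported in $\Pi_\theta$, then
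$$\Big\|\sum_\theta F_\theta\Big\|_{p_0}\ll_\epsilon\sigma^{-\epsilon}\Big(\sum_\theta\|F_\theta\|_{p_0}^2\Big)^{1/2}.$$
Suppose that at most $M$ of the $F_\theta$ are non-zero. Then, for $p\ge p_0$,
\begin{equation}\label{decoupling}
\Big\|\sum_\theta F_\theta\Big\|_p^p\ll\sigma^{-1/4}M^{p-2-2/d}\sum_\theta\|F_\theta\|_p^p.
\end{equation}
To see this, take kernels $k_\theta$ with $\|k_\theta\|_1\ll1$, whose Fourier transforms equal $1$ on $\Pi_\theta$ and are supported in a set of the same type with larger constants. Consider the map $(h_\theta)\mapsto\sum h_\theta*k_\theta$, summed over the $M$ caps in question. It has norm $O(\sigma^{-\epsilon}M^{1/2-1/p_0})$ from $\ell^{p_0}(L^{p_0})$ to $L^{p_0}$, and norm $O(M)$ from $\ell^\infty(L^\infty)$ to $L^\infty$. The Riesz--Thorin theorem gives \eqref{decoupling}.

Fix a Schwartz function $\psi$ on $\R$ such that $\widehat\psi\ge0$, the support of $\widehat\psi$ lies in $[1/2,2]$, and $\sum_{j\in\Z}\widehat\psi(\tau/2^j)=1$ for $\tau>0$. For $L>0$ and $(u,s)\in\R^{n+1}\times\R$ define
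$$g_L(u,s)=\sum_v\psi\big(L(\ip vu-s)\big),\qquad J(L)=\int_{1/2\le|(u,s)|\le1}|g_L|^p\,du\,ds.$$

\begin{lemma}\label{shell}
Let $3\le p\le d-1$. Then
\\ a) $J(L)\ll(T/L)^p$ for $0<L\le T$;
\\ b) $J(L)\ll\sigma^{d+5/4}(T/L)^p$ for $T^{1/4}\le L\le1/\Delta$.
\end{lemma}

\begin{proof}
We have
$$|g_L(u,s)|\ll\sum_{j\in\Z}(1+|j|)^{-2}\,\#\{v:|\ip vu-s-j/L|\le1/L\},$$
so a) follows from Lemma \ref{moments} b).

For b), note that $d\ge4$, so that $p\ge p_0$. Fix $s\in[-1,1]$, and let $g_Q(u)$ be the part of $g_L(u,s)$ coming from the cell $Q$. In the same way, Lemma \ref{moments} a) gives
\begin{equation}\label{cellnorm}
\int_U|g_Q|^p\,du\ll\sigma\,(\sigma^dT/L)^p
\end{equation}
for every unit ball $U$. Cover $D_s=\{u:1/2\le|(u,s)|\le1\}$ by boundedly overlapping balls of radius $\sigma$ with centres $u_*\in D_s$. Call a cell \emph{active} for $u_*$ if one of its members has $|\ip v{u_*}-s|\le C_2\sigma$, where $C_2$ is a large constant. Since $L\sigma\ge T^{1/6}$, the inactive cells contribute $O(T^{-10})$ to $g_L$ on the ball about $u_*$. This is negligible.

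Put $\mu=1/\max(|s|,\sigma)$ and $a_\theta=\ip{(1,\omega_\theta)}{u_*}$. The members of an active cell of $\theta$ satisfy
$$|v_0a_\theta-s|\ll\sigma.$$
This has two consequences. First, each cap has $O(\mu)$ active cells. This is trivial for $|s|\ll\sigma$. Otherwise $|a_\theta|\asymp|s|$, which confines $v_0$ to an interval of length $O(\sigma/|s|)$. Second, only $O(\sigma^{-d}/\mu)$ caps have an active cell. This is trivial for $|s|>1/4$. Otherwise $|u_*|\asymp1$, and we use \eqref{belt} together with $|a_\theta|\ll1/\mu$.

Let $\chi$ be a Schwartz function on $\R^{n+1}$ with $|\chi|\ge1$ on the unit ball and $\widehat\chi$ supported in the unit ball. Put $\chi_*(u)=\chi((u-u_*)/\sigma)$. The frequencies of $g_Q$ are the vectors $\tau Lv_0(1,-\omega_v)$ with $1/2\le\tau\le2$. Since $X^{-2}\le\sigma^2$ and $1/\sigma\le L\sigma^2$, the function $\chi_*g_Q$ has Fourier support in $\Pi_\theta$ for each cell $Q$ of $\theta$. We apply \eqref{decoupling}, and then H\"older's inequality inside each cap, to get
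$$\Big\|\chi_*\sum_{Q\text{ active}}g_Q\Big\|_p^p\ll\sigma^{-1/4}\Big(\frac{\sigma^{-d}}\mu\Big)^{p-2-2/d}\mu^{p-1}\sum_Q\|\chi_*g_Q\|_p^p.$$
Now we sum over $u_*$. We have $\sum_{u_*}|\chi_*(u)|^p\ll(1+|u|)^{-n-2}$, and there are $O(\sigma^{-d-1})$ cells. By \eqref{cellnorm},
\begin{align*}
\int_{D_s}|g_L|^p\,du&\ll\sigma^{-1/4-d(p-2)+2}\,\mu^{1+2/d}\,\sigma^{-d}(\sigma^dT/L)^p\\
&=\sigma^{d+7/4}\mu^{1+2/d}(T/L)^p.
\end{align*}
Finally $\int_{-1}^1\mu^{1+2/d}ds\ll\sigma^{-2/d}\le\sigma^{-1/2}$.
\end{proof}

\subsection{Counting affine relations}

\begin{proposition}\label{relations}
Let $3\le p\le d-1$ and $C'\ge1$. Let $Z$ be the number of $p$-tuples of members for which there is a unit vector $t\in\R^p$ with
$$\min_i|t_i|\ge T^{-1/4},\qquad\Big|\sum_it_iv_i\Big|+\Big|\sum_it_i\Big|\le C'\Delta.$$
Then $Z\ll\sigma T^{p-1}$.
\end{proposition}

\begin{proof}
Let $T^{1/2}\le L\le1/\Delta$. Splitting the unit ball into dyadic shells and rescaling, we obtain
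$$\int_{|(u,s)|\le1}|g_L|^p=\sum_{i\ge0}2^{-i(n+2)}J(2^{-i}L)\ll(\sigma^{d+5/4}+T^{-1})(T/L)^p.$$
Here we used Lemma \ref{shell} b) for $2^i\le T^{1/4}$, Lemma \ref{shell} a) for the other $i$, and $n+2-p\ge4$. The term $T^{-1}$ is smaller than $\sigma^{d+5/4}$. Put
$$F=\Delta\sum_LL\,(g_L+\overline{g_L}),$$
where $L$ runs over the powers of $2$ in $[T^{1/2},1/\Delta]$. As $\Delta T=\sigma^{-d}$, we get
\begin{equation}\label{upper}
\int_{|(u,s)|\le1}|F|^p\ll(\log T)^p(\Delta T)^p\sigma^{d+5/4}\ll\sigma(\Delta T)^{p-1}.
\end{equation}
On the other hand,
$$F(u,s)=\Delta\sum_v\int_\R h(\tau)e^{2\pi i\tau(\ip vu-s)}\,d\tau,\qquad h(\tau)=\sum_L\widehat\psi(|\tau|/L).$$
The function $h$ is non-negative, and it equals $1$ for $2T^{1/2}\le|\tau|\le1/(2\Delta)$. Choose a smooth even function $\Phi$, supported in the unit ball of $\R^{n+2}$, with $\widehat\Phi\ge0$ and $\widehat\Phi(0)>0$. Write $\tilde v=(v_0,-v_0\omega_v,-1)$. Then
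$$\int F^p\,\Phi=\Delta^p\sum_{\vv}\int_{\R^p}h(\tau_1)\cdots h(\tau_p)\,\widehat\Phi\Big(\sum_i\tau_i\tilde v_i\Big)\,d\tau,$$
and every term is non-negative.

Take a tuple counted by $Z$, and a small constant $c>0$. Consider the $\tau$ within distance $c$ of the segment $\{rt:c/\Delta\le r\le2c/\Delta\}$. They form a set of volume $\gg1/\Delta$. On this set $T^{4/5-1/4}\ll|\tau_i|\le1/(2\Delta)$, so that $h(\tau_i)=1$. Also $|\sum\tau_i\tilde v_i|=O(c)$, so that the value of $\widehat\Phi$ is $\gg1$. Hence $\int F^p\Phi\gg Z\Delta^{p-1}$. Comparison with \eqref{upper} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negligible}]
We use induction on $p$. Take $\alpha=\min(\epsilon,\kappa/5)$ in \eqref{scales}. All the tuples in the sum then have $\sv(\vv)\le\sigma$.

We first treat those with $\sv(\vv)\ge\Delta$. For each $b\in(3C/T)\Z^p$ with $|b|\le\Delta$ there is a vector $e_b$ with $\ip{v_i}{e_b}=b_i$ for all $i$ and $|e_b|\le|b|/\sv(\vv)\le1$. The translates $E(\vv)+e_b$ are disjoint, and there are $\gg(\Delta T)^p=\sigma^{-dp}$ of them. On each of them $|u|\le C+1$ and $|\ip{v_i}u-1|\le2\Delta$. Set
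$$N_\theta(u)=\#\{v\in\theta:|\ip vu-1|\le2\Delta\}.$$
The contribution of these tuples is therefore
$$\ll\sigma^{dp}\sum_{(\theta_1,\dots,\theta_p)\text{ singular}}\ \int_{|u|\le C+1}N_{\theta_1}(u)\cdots N_{\theta_p}(u)\,du.$$
For a given $u$, the members counted by $N_\theta(u)$ have $v_0\ip{(1,\omega_\theta)}u=1+O(\sigma)$. So they lie in $O(1)$ cells. Summing Lemma \ref{moments} a) over the $O(1/\sigma)$ cells of $\theta$, we get $\int N_\theta^p\ll1$. By H\"older's inequality and \eqref{singular}, the contribution is $O(\sigma)$.

Now let $\sv(\vv)<\Delta$ and $E(\vv)\ne\emptyset$. There is a unit vector $t$ with $|\sum t_iv_i|<\Delta$. Pairing with a point of $E(\vv)$ shows that $|\sum t_i|\ll\Delta$ as well. If $p=2$, this gives $|v_1-v_2|\ll\Delta$. Since $|E(\vv)|\ll1/T$, (A3) bounds the contribution by $O(T^{-1/4})$. This settles $p=2$.

Let $p\ge3$ and $\epsilon_1=\alpha/(2p)$. Suppose first that $\vv$ has a subtuple $\vv'$ of length $p-1$ with $\sv(\vv')\le T^{-\epsilon_1}$. By induction, the union $\Omega$ of all such sets $E(\vv')$ has measure $O(T^{-\eta_1})$ for some $\eta_1>0$. By H\"older's inequality and Lemma \ref{moments} b) with $q=d-1/2>p$, these tuples contribute at most
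$$\int_\Omega\big(\#\{v:|\ip vu-1|\le C/T\}\big)^p\,du\ll T^{-\eta_1(1-p/q)}.$$

In the remaining case every subtuple of length $p-1$ has $\sv(\vv')>T^{-\epsilon_1}$. Then $|t_i|\ge T^{-1/4}$ for all $i$, since otherwise deleting $v_i$ would leave a subtuple with $\sv(\vv')\ll T^{-1/4}$. By Proposition \ref{relations} there are $O(\sigma T^{p-1})$ such tuples. For each of them
$$|E(\vv)|\le|E(\vv')|\ll(T^{\epsilon_1}/T)^{p-1}\le\sigma^{-1/2}T^{1-p}.$$
Their contribution is $O(\sigma^{1/2})$.
\end{proof}

\section{The transversal case}\label{transversal}

Fix a ball $B\subset\Hn$ and a bounded box $I=I_1\times\dots\times I_k$. Let $N_I(z,t)$ be the number of $k$-tuples of distinct orbit points with $\lambda(z,x_i)-t\in I_i$ for all $i$. For an interval $\mathcal C\subset[\Lambda^{-1}(T),\Lambda^{-1}(2T)]$ put
$$D=\{u=Xz/c:\ z\in B,\ c\in\mathcal C\}.$$
We have $c\asymp X$, so $D$ lies in a fixed compact subset of the interior of the cone. We regard $z$ and $c$ as functions of $u$ near this set.

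\begin{proposition}\label{mainterm}
There is an $\eta>0$ such that the following hold uniformly in $\mathcal C$.
\\ a) If $2\le k\le n-2$, then
$$\int_DN_I(z,\Lambda(c))\,du=|D||I|+O(T^{-\eta}).$$
b) If $2k\le n-2$, then
$$\int_DN_I(z,\Lambda(c))\,N_I(z,\Lambda(ac))\,du=|D||I|^2+O(T^{-\eta})$$
for all $a\in[1/2,2]$ outside a set of measure $O(T^{-1/4})$ that does not depend on $\mathcal C$. For every $a\in[1/2,2]$ the integral is $O(1)$.
\end{proposition}

\begin{proof}
In case a) we use the family $\V$, with $p=k$ and $a_i=1$. In case b) we use $\V_a$, with $p=2k$, and we put $a_i=1$, $a_{k+i}=a$, $I_{k+i}=I_i$ for $i\le k$. In both cases $p\le d-1$. The entry $v_i$ of a tuple runs over the first part $\V$ of the family if $i\le k$, and over the second part $a^{-1}\V$ if $i>k$. If $C_0$ is large, these parts include all the orbit points that occur below.

For $v=x/(a_iX)$ we have $\ip vu=\ip xz/(a_ic)$. The condition $\lambda(z,x)-\Lambda(a_ic)\in I_i$ thus reads $\ip vu-1\in J_i(u)$, where
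$$J_i(u)=\{y:\Lambda(a_ic(1+y))-\Lambda(a_ic)\in I_i\}.$$
Put $H_i(u)=a_ic\,\Lambda'(a_ic)\asymp T$. For small $y$ and $e$,
\begin{equation}\label{taylor}
\begin{gathered}
\Lambda(a_ic(1+y))-\Lambda(a_ic)=H_i(u)y+O(Ty^2),\\
H_i(u+e)=H_i(u)(1+O(|e|)).
\end{gathered}
\end{equation}
In particular $J_i(u)\subset[-C/T,C/T]$ for some constant $C$. The last assertion of b) now follows from Lemma \ref{moments} b).

From now on the family is admissible, by Lemma \ref{admissible}. The integral to be evaluated is the sum, over tuples of distinct members, of
$$m(\vv)=|\{u\in D:\ip{v_i}u-1\in J_i(u)\text{ for all }i\}|.$$
Take $\alpha=\kappa/5$. By Proposition \ref{negligible}, the tuples with $\sv(\vv)\le\sigma$ contribute $O(T^{-\eta})$. A tuple with $\sv(\vv)>\sigma$ automatically has distinct members.

Let $\sv(\vv)>\sigma$. For every $b\in[0,\sigma^2]^p$ there is an $e$ with $\ip{v_i}e=b_i$ for all $i$ and $|e|\ll\sigma$. Let $D^+$ be the $C_3\sigma$-neighbourhood of $D$, and $D^-$ the set of points at distance more than $C_3\sigma$ from its complement. Define $I_i^\pm$ in the same way from $I_i$. Then $|D^+\setminus D^-|\ll\sigma$. We translate the set defining $m(\vv)$ by $e$. If $C_3$ is large, \eqref{taylor} shows that $m(\vv)$ lies between the two numbers
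$$|\{u\in D^\pm:\ip{v_i}u-1-b_i\in I_i^\pm/H_i(u)\text{ for all }i\}|.$$
Averaging over $b$, we see that $m(\vv)$ lies between the two numbers
\begin{equation}\label{sandwich}
\int_{D^\pm}\prod_{i\le p}\frac{|I_i^\pm|}{\sigma^2H_i(u)}\,\mathbf 1\big[\ip{v_i}u-1\in K^\pm\big]\,du.
\end{equation}
Here $K^\pm=[\mp C_4/T,\ \sigma^2\pm C_4/T]$, with $C_4$ another constant.

Fix $u\in D^+$. By \eqref{count} and \eqref{taylor}, the number of $v_i$ with $\ip{v_i}u-1\in K^\pm$ is
$$\sigma^2H_i(u)+O(\sigma^4T+T^{1-\kappa})=\sigma^2H_i(u)(1+O(\sigma)).$$
Those in one cap lie in $O(\sigma^{-d})$ balls of radius $\sigma^2$, so by (A2) they number $O(\sigma^{d+2}T)$. By \eqref{singular}, only $O(\sigma(\sigma^2T)^p)$ of the resulting tuples have $\sv(\vv)\le\sigma$. Hence, for either sign, the sum of \eqref{sandwich} over the tuples with $\sv(\vv)>\sigma$ is $|D|\prod_{i\le p}|I_i|+O(\sigma)$.
\end{proof}

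\section{Averaging over the centre}\label{averaging}

\begin{proposition}\label{variance}
There is an $\eta>0$ such that, for $T\le T'\le2T$,
\begin{align}
\int_B\int_T^{T'}\big(N_I(z,t)-|I|\big)\,dt\,dz&\ll T^{1-\eta}&&(2\le k\le n-2),\label{first}\\
\int_B\Big|\int_T^{T'}\big(N_I(z,t)-|I|\big)\,dt\Big|^2dz&\ll T^{2-\eta}&&(2\le k\le n/2-1).\label{second}
\end{align}
\end{proposition}

\begin{proof}
We have $du=X^{n+1}c^{-n-2}\,dc\,dz$. Proposition \ref{mainterm} is uniform in $\mathcal C$. By partial integration we may therefore insert any bounded monotone function of $c$ as a weight.

With $t=\Lambda(c)$, the measure $T^{-1}dt\,dz$ is $du$ times such a weight. This gives \eqref{first}. With $t'=\Lambda(ac)$, the measure $T^{-2}dt\,dt'\,dz$ is $du\,da$ times such a weight. The conditions $t,t'\in[T,T']$ force $1/2\le a\le2$, and for fixed $a$ they restrict $c$ to an interval. Integrating Proposition \ref{mainterm} b) over $a$, we get
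$$\int_B\Big(\int_T^{T'}N_I(z,t)\,dt\Big)^2dz=\vol(B)(T'-T)^2|I|^2+O(T^{2-\eta}).$$
Together with \eqref{first} this gives \eqref{second}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmae}]
Let $T_j=j^{5/\eta}$, so that $T_{j+1}-T_j\asymp T_j/j$. By \eqref{second},
$$\sum_j\int_B\Big|\frac1{T_{j+1}-T_j}\int_{T_j}^{T_{j+1}}N_I(z,t)\,dt-|I|\Big|^2dz\ll\sum_jj^{-3}<\infty.$$
Hence the mean of $N_I(z,\cdot)$ over $[T_j,T_{j+1}]$ tends to $|I|$ for almost every $z\in B$. Since $N_I\ge0$ and $T_{j+1}/T_j\to1$, it follows that
$$\nu_{z,T}(I):=\frac1T\int_0^TN_I(z,t)\,dt\longrightarrow|I|.$$
For almost every $z\in\Hn$ this holds for all boxes with rational endpoints at once. The same formula, with $I$ any Borel set, defines a positive measure $\nu_{z,T}$ on $\R^k$. Approximating from above and below by step functions, we get $\nu_{z,T}(F)\to\int F$ for every compactly supported Riemann integrable $F$.

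We may assume $f\ge0$. For $F(y)=\mathbf 1_{[0,1]}(y_1)f(y_2-y_1,\dots,y_k-y_1)$ we have $\int F=\int f$ and
\begin{equation}\label{compare}
(T-1)\,\nu_{z,T-1}(F)\le T\,R_k(f,T;z)\le T\,\nu_{z,T}(F)+O(1).
\end{equation}
The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmean}]
Summing \eqref{first} over dyadic intervals gives $\int_B\nu_{z,T}(I)\,dz\to\vol(B)|I|$ for every box $I$. We conclude as before, since \eqref{compare} is uniform for $z\in B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
Let $h_j$ be the number of $i>j$ with $\lambda_i-\lambda_j\le r$. Then $\binom{h_j}{l}$ counts the sets of $l+1$ indices with least element $j$ whose values have diameter at most $r$. The set of $y\in\R^l$ for which $\{0,y_1,\dots,y_l\}$ has diameter at most $r$ has volume $(l+1)r^l$. By Theorem \ref{thmae} and \eqref{count},
$$\frac1N\sum_{j\le N}\binom{h_j}{l}\longrightarrow\frac{(l+1)r^l}{(l+1)!}=\frac{r^l}{l!}\qquad(0\le l\le m).$$
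By Bonferroni's inequalities, every limit point of the proportion of $j\le N$ with $h_j=0$ lies between $\sum_{l<m}(-r)^l/l!$ and $\sum_{l\le m}(-r)^l/l!$. So does $e^{-r}$.
\end{proof}

Theorem \ref{thmae} and Corollary \ref{gaps} support the following statement, which remains open.

\begin{conjecture}\label{conj}
Let $n\ge2$, let $\G$ be a lattice in $SO^+(1,n)$ and let $w\in\Hn$. For almost every $z$ the numbers $\lambda(z,x)$ have Poissonian correlations of every order.
\end{conjecture}

\section{An arithmetic example}\label{arithmetic}

Let $\G=SO^+(1,n)\cap SL_{n+1}(\Z)$ and $w=o$. The numbers $\cosh\rho(o,x)$, $x\in\G o$, are integers, so the distances from $o$ have large multiplicities. Phillips and Rudnick \cite{pr} used multiplicities of this kind to bound the error term in \eqref{count} from below. They also limit the range of Theorem \ref{thmmean}.

\begin{proposition}
Let $n\ge5$ and $k\ge n+3$. Let $B$ be a ball centred at $o$, and let $f\ge0$ be equal to $1$ near the origin. Then
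$$\int_BR_k(f,T;z)\,dz\gg T^{(n-4)/(n-1)}.$$
\end{proposition}

\begin{proof}
By \eqref{count} there are $\asymp T$ orbit points with $\lambda(o,x)\le T/2$. Their coordinates $x_0$ are integers of size $O(X)$. By convexity, $\gg X(T/X)^k$ tuples of $k$ distinct such points share the same value of $x_0$.

Let $\rho(z,o)\le c/T$, where $c>0$ is a small constant. Then $\ip zx=x_0+O(cX/T)$, and so $\lambda(z,x)=\Lambda(x_0)+O(c)$. Hence $f$ takes the value $1$ at each of these tuples, and $R_k(f,T;z)\gg(T/X)^{k-1}$. Such $z$ fill a set of volume $\gg T^{-d-1}$. Since $k-1\ge d+3$, the integral is
$$\gg T^{(d+3)(1-1/d)-d-1}=T^{(d-3)/d}.\qedhere$$
\end{proof}

\end{document}
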